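# Smooth rational varieties that are not uniformly rational, and the failure of Coolidge's criterion in every dimension ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether every point of a smooth rational variety has a Zariski neighbourhood isomorphic to an open subset of affine space. We give explicit counterexamples in every dimension $n\ge3$, over every field. One is the complex threefold
$$t+q(s^{12}+t^{12})+y(s+yq^2)^2=0.$$
We show that the local rings of smooth complex rational $n$-folds have arbitrarily many moduli. We also construct, for every $n\geq 3$, rational hypersurfaces in $\mathbb P^n$ of log Kodaira dimension $-\infty$ that no Cremona transformation contracts, and whose minimal Cremona degree is arbitrarily large.

## 1. Introduction

When can a rational subvariety of a rational variety be straightened, that is, carried onto a linear subspace by a birational map to $\mathbb P^n$ defined at its generic point? We treat the two extreme cases, points and divisors.

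### Points

Inside $\mathbb P^n$ there is no obstruction in codimension at least two: birational subvarieties are Cremona equivalent, by Mella and Polastri [MP]. On an arbitrary smooth rational variety, the case of a point already leads to a question of Gromov [Gr, 3.5.E‴]. A variety is *uniformly rational* if every point has a Zariski neighbourhood isomorphic to an open subset of $\mathbb A^n$. Gromov asked whether every smooth (complete) rational variety is uniformly rational.

Over $\mathbb C$ the answer is yes in dimension at most two. The property is preserved by smooth blow-ups [Gr, BHSV, BB] and holds for several special classes [BB, LP]. The strongest general results are Banecki's. A smooth rational variety $X$ is uniformly retract rational [Ba1], and $X\times\mathbb A^2$ is uniformly rational [Ba2]. The second proof rests on Mella's theorem on Cremona equivalence of cones [Me1].

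The preprint [Kar] announces counterexamples for $n\ge4$, by an argument with Seshadri constants, and claims none for $n=3$. Later literature continues to list the question as open [Ba2, Mo]. We do not use [Kar].

**Theorem A.** *Let $\Bbbk$ be a field and $n\ge3$. Let $d$ be invertible in $\Bbbk$, with $2d+3\ge9n$. The hypersurface*
$$X=\{\,t+q\,(s^d+t^d+u_1^d+\dots+u_{n-3}^d)+y\,(s+yq^2)^2=0\,\}\subset\mathbb A^{n+1}$$
*is smooth and rational, but no birational map $X\dashrightarrow\mathbb P^n$ is regular at the origin. In particular, $X$ is not uniformly rational.*

In characteristic zero, a smooth compactification of $X$ is a projective counterexample. So over $\mathbb C$ Gromov's question has a negative answer exactly in dimensions $n\ge3$.

It also follows that no birational self-map of $X$ that is regular at the origin sends it to a general point. Thus the theorem of Mella and Polastri does not extend to smooth rational ambient varieties, even for points.

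The failure is large. Theorem 7 below recovers a projective hypersurface of degree $2d+3$ from the abstract local ring, and this gives the following.

**Theorem B.** *Over $\mathbb C$:*

1. *For each $n\ge3$, the local rings at closed points of smooth rational $n$-folds have arbitrarily many moduli. Precisely, there are families of pointed smooth rational $n$-folds, over bases of arbitrarily large dimension, in which each isomorphism class of local $\mathbb C$-algebras occurs only within a subvariety of dimension at most $n^2-1$.*
2. *For each $n\ge4$, there is a single smooth projective rational $n$-fold whose closed points have uncountably many non-isomorphic local $\mathbb C$-algebras.*

By [Ba2], all these pointed $n$-folds become locally isomorphic after multiplication by $\mathbb A^2$.

### Divisors

For an irreducible hypersurface $S\subset\mathbb P^n_{\mathbb C}$, put $\bar\kappa(\mathbb P^n,S)=\kappa(W,K_W+S_W)$. Here $W$ is a log resolution and $S_W$ is the strict transform of $S$.

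Coolidge's criterion says that a rational plane curve is Cremona equivalent to a line if and only if $\bar\kappa=-\infty$ [Co, KuM]. The main theorem of Mella's paper [Me2], the starting point of this work, states that the criterion fails in $\mathbb P^3$ for a general rational sextic scroll. Mella notes there that the lack of a conceptual method prevents a more general treatment.

I know of no earlier example with $n\geq4$. Taking cones gives none, by [Me1].

**Theorem C.** *For every $n\ge3$ and every $k_0$ there is an irreducible rational hypersurface $S\subset\mathbb P^n_{\mathbb C}$ with $\bar\kappa(\mathbb P^n,S)=-\infty$ such that every Cremona transformation maps $S$ birationally onto a hypersurface of degree at least $k_0$.*

So rational hypersurfaces with $\bar\kappa=-\infty$ form one Cremona class when $n=2$. For each $n\ge3$ they form infinitely many classes, with no bounded set of representatives. The proof is independent of [Me2].

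### Method

In each case we construct a pluricanonical form with too few poles to exist on $\mathbb P^n$.

For Theorem A, the variety $X$ is birational to $\mathbb P^{n-1}\times\mathbb P^1$. Lemma 4 shows that every multisection avoiding the origin has multiplicity between one third and one half of its degree along a fixed subvariety. For such multisections, the trivial fibration behaves like a conic bundle with large discriminant. We can then adapt Sarkisov's rigidity argument by elementary transformations [Sa].

For Theorem C, we combine a Noether–Fano computation for five conjugate lines in a plane over a function field with weak positivity.

## 2. Conventions

The ground field $\Bbbk$ is algebraically closed. This suffices for Theorem A, because the rational parametrization of $X$ given below is defined over the prime field.

Let $F$ be a function field of dimension $n$. A *divisor of $F$* is a divisorial valuation with value group $\mathbb Z$. We identify it with the corresponding prime divisor on any normal model where it appears.

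If $K\subset F$ is a function subfield, a divisor $v$ of $F$ is of one of two kinds:

- *horizontal*: $v$ is trivial on $K$;
- *vertical*: $v|_K=e\,w$, where $w$ is a divisor of $K$ and $e\ge1$ is an integer.

This follows from Abhyankar's inequality and [KM, Lemma 2.45].

A *form of weight $r$* is a nonzero element $\omega\in(\Omega^n_F)^{\otimes r}$. We write $\operatorname{ord}_v\omega$ for its order of vanishing along $v$ **divided by $r$**. With this normalization, the divisor of any form on $\mathbb P^n$ has degree $-(n+1)$.

If $v$ has a centre on a smooth model $Y$, its discrepancy $a_Y(v)$ is the order at $v$ of a local generator of $\Omega_Y^n$. We recall a standard fact, valid in any characteristic.

**Lemma 1.** *Let $\Gamma$ be an effective $\mathbb Q$-divisor on a smooth variety $Y$. Suppose that the centre $\xi$ of $v$ has codimension at least two and that $\operatorname{mult}_\xi\Gamma\le1$. Then $a_Y(v)\ge v(\Gamma)$.*

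*Proof.* Localize at $\xi$ and blow it up. The exceptional divisor has discrepancy $\operatorname{codim}\xi-1-\operatorname{mult}_\xi\Gamma\ge0$ for the pair. The strict transform of $\Gamma$ has multiplicity at most $1$ at every point over $\xi$. Finitely many such blow-ups extract $v$ [KM, Lemma 2.45], so we conclude by induction. ∎

## 3. The hypersurfaces

Let $n\geq 3$, $b=(s,t,u_1,\dots,u_{n-3})$ and $K=\Bbbk(b)$. Let $B=\mathbb P^{n-1}$ be the projective closure of $\mathbb A^{n-1}_b$.

Let $g(b)$ be homogeneous of degree $d\ge2$, with $d$ invertible in $\Bbbk$. Call $g$ *admissible* if both $g$ and $g(s,0,u)$ are nonsingular, meaning that for each of them the partial derivatives vanish simultaneously only at the origin. This is an open condition, satisfied by the Fermat polynomial.

Fix an admissible $g$. Put $p=s+yq^2$ and
$$X=X_g=\{t+qg+yp^2=0\}\subset\mathbb A^{n+1}_{b,q,y},\qquad Z_g=\{s=t=q=y=g=0\}\subset X .$$
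The set $Z_g$ contains the origin. With a further variable $z$, put
$$f_2=sz^2-t,\qquad f_3=z^3+g,\qquad \delta=t^3-s^3g^2 .$$
Let $C\subset\mathbb A^n_{b,z}$ be the scheme $\{f_2=f_3=0\}$. Let $\Delta=\Delta_g\subset B$ be the closure of $\{\delta=0\}$; it has degree $2d+3$.

**Lemma 2.** *The polynomial $\delta$ is irreducible. The scheme $C$ is integral and projects birationally onto $\Delta$. Every point of $\Delta$ has multiplicity at most $5$.*

*Proof.* Since $s\nmid\delta$, we may invert $s$ and write $b=s\,(1,\tau,u')$. Then
$$\delta=s^3(\tau^3-s^{2d}\gamma^2),\qquad \gamma=g(1,\tau,u').$$
Here $\gamma$ is nonconstant, squarefree and prime to $\tau$. So $\tau^3/\gamma^2$ has order $3$ along one prime divisor and order $-2$ along another. It is therefore not a constant times a proper power. Capelli's criterion for binomials and Gauss's lemma show that $\delta$ is irreducible.

Eliminating $t$ identifies $C$ with the hypersurface $z^3+g(s,sz^2,u)=0$. Neither $s$ nor $z$ divides this equation, so $t=sz^2$ is not a zero divisor on $C$. Over $t\ne0$ the projection $C\to\{\delta=0\}$ is an isomorphism of schemes, with inverse $z=-sg/t$. This proves the second assertion.

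The derivation $s\partial_s+\sum u_i\partial_{u_i}$ sends $z^3+g(s,sz^2,u)$ to $d\cdot g$, which equals $-d\cdot z^3$ on $C$. Hence $C$ and $\Delta$ are smooth at affine points with $t\neq0$.

At the origin, $\Delta$ has multiplicity $3$. At the other affine points with $t=0$, restrict $\delta$ to that hyperplane. The result $-s^3g(s,0,u)^2$ has multiplicity at most $5$. At infinity the restricted equation is $-s^3g^2$, which again has multiplicity at most $5$. ∎

**Lemma 3.** *$X$ is smooth and irreducible. Its function field is $F=K(z)$, where $z=p/q$.*

*Proof.* Where $q\ne0$ we can replace the coordinate $y$ by $z$, since $y=(zq-s)/q^2$. The equation becomes
$$q f_3=f_2. \tag{1}$$
This is irreducible and linear in $q$. Since $q$ does not divide $\Phi=t+qg+yp^2$, the variety $X$ is integral, with function field $K(z)$.

The partial derivatives of $\Phi$ are
$$\Phi_t=1+qg_t,\quad \Phi_s=qg_s+2yp,\quad \Phi_{u_i}=qg_{u_i},\quad \Phi_q=g+4y^2qp,\quad \Phi_y=p(p+2yq^2).$$
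At a singular point of $X$ we have $q\ne0$ and $g_t\ne0$, so $b\neq 0$. If $p=0$, then $g=t=g_s=g_{u_i}=0$, contradicting admissibility.

Hence $p=-2yq^2\ne0$. It follows that $s=-3yq^2$, $g=8y^3q^3\ne0$ and $t=-12y^3q^4=-2yps$. Euler's formula now gives
$$0=s\Phi_s+t\Phi_t+\sum u_i\Phi_{u_i}=t+2yps+d\cdot qg=d\cdot qg\ne0,$$
a contradiction. ∎

## 4. Divisors that miss the point

Fix $x\in Z_g$. A divisor of $F$ *misses $x$* if some element of $\mathcal O_{X,x}$ has a pole along it.

The horizontal divisors of $F=K(z)$ are $z=\infty$ and those defined by irreducible polynomials $P\in\Bbbk[b,z]$ of positive degree in $z$. The next lemma is the key step.

**Lemma 4.** *A horizontal divisor $v$ that misses $x$ is defined by such a polynomial $P$. The numbers $N=\deg_zP$ and $m=\operatorname{mult}_CP$ satisfy*
$$2m\le N\le3m .$$
*In particular $N\ge2$.*

*Proof.* The divisor $\{q=0\}\subset X$ is given by $t=-ys^2$. It is irreducible and dominates $B$, and $p=s$ on it. So it is the horizontal divisor $z=\infty$. It contains $x$, so it is not $v$. This proves the first assertion.

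Let $I=(f_2,f_3)$, a prime ideal by Lemma 2. Take $m$ maximal with $P\in I^m$, and write
$$P=\sum_{i=0}^m c_i(b,z)\,f_3^{\,i}f_2^{\,m-i}.$$
The $c_i$ are polynomials, not all in $I$. Since $f_2,f_3$ are regular parameters at the generic point of $C$, this $m$ equals $\operatorname{mult}_CP$.

Put $\varepsilon=p^3+gq^3\in\mathcal O(X)$. By (1), $f_3=\varepsilon/q^3$ and $f_2=\varepsilon/q^2$. Consider the rational function
$$\psi=\frac{q^NP(b,p/q)}{\varepsilon^m}=\sum_{i=0}^m c_i(b,z)\,q^{\,N-2m-i}. \tag{2}$$
The first expression is regular where $\varepsilon\ne0$, and the second where $q\ne0$. On $\{q=0\}$ we have $\varepsilon=s^3$, so $\{q=\varepsilon=0\}$ has codimension two. As $X$ is smooth, $\psi$ is regular on $X$.

We examine the prime divisors of $X$ on which $\psi$ could vanish.

- On $\{q=0\}$, the function $\psi$ is $s^{N-3m}$ times the leading coefficient of $P$. This is not identically zero.
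- By (1), $\{\varepsilon=0,\ q\ne0\}=C\times\mathbb G_m$. Here $\psi$ is not identically zero, because some $c_i\notin I$.
- Every other prime divisor meets $\{q\varepsilon\ne0\}$. By (1) this is the open set $\{f_2f_3\ne0\}\subset\mathbb A^n_{b,z}$, and there $\psi$ is $P$ times a unit.

So the only possible zero of $\psi$ is $v$. Since $v$ misses $x$, we get $\psi(x)\ne0$.

Now restrict to the line $\{b=b(x),\ y=0\}$, with coordinate $q$. It lies in $X$ and passes through $x$ at $q=0$. On it $p=0$, so $z=0$ for $q\neq0$. By (2), the restriction of $\psi$ is
$$\sum_{i=0}^m c_i(b(x),0)\,q^{\,N-2m-i}.$$
Its constant term is $\psi(x)\ne0$. Hence $N-2m=i$ for some $0\le i\le m$. ∎

Let $v_1\ne v_2$ be horizontal divisors, defined by $P_1,P_2$ of degrees $N_1,N_2$ in $z$. Define the relative form
$$\Theta=\frac{\operatorname{Res}(P_1,P_2)}{P_1^{N_2}P_2^{N_1}}\,(dz)^{\otimes N_1N_2}.$$
View the $P_i$ as binary forms and $dz$ as $z_0dz_1-z_1dz_0$. The usual transformation rules for the resultant show that $\Theta$ is unchanged by rescaling the $P_i$ and by coordinate changes in $\mathrm{GL}_2(K)$. So $\Theta$ depends only on $v_1$, $v_2$ and the extension $F/K$.

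For a form $\eta$ of $K$ of weight $r$, write $\Theta\wedge\eta$ for the form $\Theta^{r}\wedge\eta^{N_1N_2}$ of $F$. It has weight $rN_1N_2$.

**Proposition 5.** *Suppose that $v_1$ and $v_2$ miss $x$.*

1. *The form $\Theta\wedge\eta$ has order $-1/N_i$ at $v_i$, and order $0$ at every other horizontal divisor.*
2. *If $v|_K=ew$, then $\operatorname{ord}_v(\Theta\wedge\eta)\ge e\operatorname{ord}_w\eta$.*
3. *If moreover $w=\Delta$, then $\operatorname{ord}_v(\Theta\wedge\eta)\ge e\,(\operatorname{ord}_w\eta+\frac19)$.*

*Proof.* Part 1 is clear from the homogeneous expression for $\Theta$.

Let $R$ be the valuation ring of $w$, with uniformizer $\varpi$. A coordinate on $\mathbb P^1_K$ determines a model $\mathbb P^1_R$. Scale the binary forms $P_i$ so that they are primitive over $R$. For closed points $\xi$ of the special fibre, put
$$\mu_i(\xi)=\frac{\operatorname{mult}_\xi P_i}{N_i},\qquad\text{and let}\qquad \rho=\frac{w(\operatorname{Res}(P_1,P_2))}{N_1N_2}\ge0 .$$
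Restricting $P_i$ to the special fibre gives
$$\sum_\xi\deg(\xi)\,\mu_i(\xi)\le1. \tag{3}$$

Suppose that $\mu_1(\xi)+\mu_2(\xi)>1$ for some $\xi$. By (3), $\xi$ has degree one, so we may assume that it is $z=\varpi=0$. Substitute $z=\varpi z'$ and divide $P_i$ by $\varpi^{N_i\mu_i(\xi)}$. The new forms are primitive, and $\rho$ changes by
$$1-\mu_1(\xi)-\mu_2(\xi)<0 .$$
At the point $\xi'=\{z'=\infty\}$ of the new special fibre we have
$$\mu_i(\xi')=1-\mu_i(\xi). \tag{4}$$
Indeed, let $\sum_{j\le N} a_jz^j$ be primitive, of multiplicity $m$ at $\xi$. The multiplicity of the new form at $\xi'$ is $\min_j\,(w(a_j)+j-m+N-j)=N-m$.

Since $N_1N_2\rho$ is a nonnegative integer, this process stops. We reach a model on which $\mu_1+\mu_2\le1$ at every closed point.

The centre of $v$ lies on the special fibre of this model. Using local equations for the $P_i$, we have
$$\operatorname{ord}_v(\Theta\wedge\eta)=e(\operatorname{ord}_w\eta+\rho)+\Big[a_{\mathbb P^1_R}(v)-\frac{v(P_1)}{N_1}-\frac{v(P_2)}{N_2}\Big].$$
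The bracket is zero if $v$ is the special fibre. Otherwise it is nonnegative by Lemma 1, which applies because $\mathbb P^1_R$ is a localization of a smooth variety. This proves part 2.

For part 3 we must show that $\rho\ge\frac19$ on the final model. Consider the following property of a model:

$(*)$ some closed point $\zeta$ has $\mu_1(\zeta),\mu_2(\zeta)\ge\frac13$ and $\mu_1(\zeta)+\mu_2(\zeta)\le1$.

Start the process from the original coordinate $z$. There $(*)$ holds by Lemmas 2 and 4, with $\zeta$ the generic point of $C$.

Each step preserves $(*)$. Its centre $\xi$ differs from $\zeta$, so $\mu_i(\xi)\le\frac23$ by (3). By (4), the new point $\xi'$ has $\mu_i(\xi')\geq\frac13$ and $\mu_1(\xi')+\mu_2(\xi')<1$.

So the final model satisfies $(*)$. The number $w(\operatorname{Res}(P_1,P_2))$ is the $R$-length of the scheme $\{P_1=P_2=0\}\subset\mathbb P^1_R$. This length is at least $\operatorname{mult}_\zeta P_1\cdot\operatorname{mult}_\zeta P_2$. Hence $\rho\ge\mu_1(\zeta)\mu_2(\zeta)\ge\frac19$. ∎

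**Corollary 6.** *Assume $2d+3\ge9n$. For a nonzero polynomial $h(b)$ of degree at most $2d+3-9n$, put*
$$\eta_h=\frac{h}{\delta}\,(ds\wedge dt\wedge du_1\wedge\dots\wedge du_{n-3})^{\otimes9}.$$
*Then $\eta_h$ has order at least $-\frac19$ at $\Delta$ and has no pole at any other divisor of $K$. If $v_1,v_2$ miss $x$, the only poles of $\Theta\wedge\eta_h$ among all divisors of $F$ are $v_1$ and $v_2$. Its order at $v_i$ is $-1/N_i\ge-\frac12$.*

*Proof.* The degree bound says that the divisor of $\eta_h$ on $B$ is at least $-\frac19\Delta$. By Lemma 2, $\frac19\Delta$ has multiplicity less than one everywhere. Lemma 1 gives the first assertion. The rest follows from Proposition 5 and Lemma 4. ∎

### Proof of Theorem A

We prove the theorem for any admissible $g$ with $2d+3\ge9n$ and any $x\in Z_g$. Smoothness and rationality are Lemma 3.

Suppose that $\varphi:X\dashrightarrow\mathbb P^n$ is birational and regular at $x$. Choose affine coordinates centred at $\varphi(x)$. They generate $F$, so one of them, say $\phi$, is not in $K$.

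For each $\lambda\in\Bbbk^*$, the function $\phi-\lambda$ is nonconstant on $\mathbb P^1_K$, so it vanishes along some horizontal divisor $v_\lambda$. This divisor misses $x$, because $(\phi-\lambda)^{-1}\in\mathcal O_{X,x}$.

The $v_\lambda$ are distinct prime divisors on $B\times\mathbb P^1$. A birational map contracts only finitely many divisors. So for almost all $\lambda$, the divisor $v_\lambda$ is the hyperplane $\{\phi=\lambda\}\subset\mathbb P^n$.

Apply Corollary 6 to two such hyperplanes. We obtain a form whose divisor on $\mathbb P^n$ has degree at least $-1$. But that degree is $-(n+1)$, a contradiction. ∎

## 5. The local ring determines $\Delta$

In this section $\Bbbk=\mathbb C$.

**Theorem 7.** *Let $g,g'$ be admissible, of degrees $d,d'$ with $2d+3>9n$ and $2d'+3>9n$. Let $x\in Z_g$ and $x'\in Z_{g'}$. If the $\mathbb C$-algebras $\mathcal O_{X_g,x}$ and $\mathcal O_{X_{g'},x'}$ are isomorphic, then some element of $\mathrm{PGL}_n(\mathbb C)$ carries $\Delta_g$ to $\Delta_{g'}$ and $b(x)$ to $b(x')$.*

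*Proof.* Identify the two local rings, and hence their fraction fields. Primes denote the objects attached to $g'$.

*Step 1: $K=K'$.* The maps to $B$ and $B'$ are both regular at $x$. So there is a smooth projective model $V$, isomorphic to $X$ near $x$, on which both are morphisms. Their general fibres $f,f'$ are smooth rational curves of canonical degree $-2$.

Let $H$ be very ample on $V$, and put $N=H\cdot f$ and $N'=H\cdot f'$. By symmetry, assume $N'\le N$. Two general members $D_1,D_2\in|H|$ are irreducible, miss $x$, and are horizontal of degree $N$ over $B$.

By Corollary 6, the forms $\Theta\wedge\eta_h$ with $\deg h\le1$ are sections of
$$9N^2\Big(K_V+\tfrac1N(D_1+D_2)\Big).$$
This divisor has degree $9N^2(-2+2N'/N)\le0$ on $f'$. So the ratios of these sections are constant on a general $f'$.

These ratios include the $N^2$-th powers of $s$, $t$ and the $u_i$. Hence $K\subset K'$. The two fields have the same transcendence degree and $K$ is algebraically closed in $F$, so $K=K'$.

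*Step 2: $\Delta=\Delta'$ as divisors of $K$.* The only pole of $\eta'_1$ is $\Delta'$, where its order is $-\frac19$. The divisor of this form on $B$ has degree $-n$. So $\Delta'$ appears on $B$ as a hypersurface of degree at least $9n$. In particular it is not the hyperplane at infinity.

The horizontal divisors $\{f_2=0\}$ and $\{f_3=0\}$ miss $x$. Indeed, $y=(zq-s)/q^2$ has a pole along the first, and $q=f_2/f_3$ has a pole along the second. Let $\Theta$ be their relative form. We have $\operatorname{Res}(f_2,f_3)=\pm\delta$.

Suppose $\Delta'\ne\Delta$, and let $v$ be the divisor $\Delta'\times\mathbb P^1$ on $B\times\mathbb P^1$. Then $\delta$, $f_2$ and $f_3$ are units at $v$. So $\operatorname{ord}_v(\Theta\wedge\eta)=\operatorname{ord}_{\Delta'}\eta$ for every $\eta$. Since $\Theta$ does not depend on the coordinate, this contradicts part 3 of Proposition 5 for $X_{g'}$.

*Step 3.* Consider the forms of $K$ of weight $9$ that have order at least $-\frac19$ at $\Delta$ and no other pole. By Corollary 6 they are exactly the nonzero sections of $9K_B+\Delta$, which is very ample. By Step 2 they are also exactly the nonzero sections of $9K_{B'}+\Delta'$.

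So the birational map $B\dashrightarrow B'$ given by $K=K'$ is an isomorphism. It carries $\Delta$ to $\Delta'$ and $b(x)$ to $b(x')$. ∎

### Proof of Theorem B

Take $d$ with $2d+3>9n$.

For part 1, use the family $(X_g,0)$, with $g$ admissible of degree $d$. Its base has dimension $\binom{d+n-2}{n-2}$, which tends to infinity with $d$. The hypersurface $\Delta_g$ determines $g$ up to sign, and $\dim\mathrm{PGL}_n=n^2-1$. Apply Theorem 7.

For part 2, take the admissible polynomial $g=s^d+t^d+su_1^{d-1}+u_2^d+\dots+u_{n-3}^d$ and a smooth compactification of $X_g$. The set $Z_g$ contains the $u_1$-axis. By Theorem 7, it suffices to show that $\Delta$ has finite stabilizer in $\mathrm{PGL}_n$.

We check that $\Delta$ is stable, using the Hilbert–Mumford criterion. Put $D=2d+3$. Take any homogeneous coordinates, with weights $r_1\ge\dots\ge r_n$ that sum to zero and are not all zero. The multiplicity of $\Delta$ at the first coordinate point is at most $5$. So its equation contains a monomial of weight at least
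$$(D-5)r_1+5r_n\ge(D-5n)r_1>0 .$$
Hence $\Delta$ is stable. ∎

## 6. Rational hypersurfaces of large Cremona degree

We work over $\mathbb C$ and keep only the notation of Section 2. We use two known results.

**Flattening** [Vi, Lemma 7.3]. Let $W_0\to B$ be a surjective morphism of smooth projective varieties with connected fibres. There are smooth projective modifications $W\to W_0$ and $\widetilde B\to B$, with an induced morphism $W\to\widetilde B$, such that every prime divisor of $W$ whose image in $\widetilde B$ has codimension at least two is exceptional over $W_0$. This property persists when $W$ is blown up further.

**Weak positivity** ([Ca, Theorem 4.13], in the form [Fu, Theorem 1.1]). Let $(W,\Gamma)$ be a projective log canonical pair, and let $f:W\to Y$ be a surjective morphism onto a smooth projective variety. If $r(K_W+\Gamma)$ is Cartier, then $\mathcal F=f_*\mathcal O_W(r(K_{W/Y}+\Gamma))$ is weakly positive. That is, for $A'$ ample and each $j\ge1$, there is $l\geq1$ such that $(\operatorname{Sym}^{jl}\mathcal F)^{**}\otimes\mathcal O(lA')$ is generically generated by global sections.

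### 6.1. Construction

Fix $n\ge3$ and $d>660n$. Let the icosahedral group $G=\mathfrak A_5$ act on the first factor of $\widehat B=\mathbb P^1\times\mathbb P^{n-3}$. The quotient is $B\cong\mathbb P^1\times\mathbb P^{n-3}$.

Put $A=\mathcal O_B(1,1)$, ignoring the second factor when $n=3$. Then $K_B+nA$ is nef.

Let $\widehat K/K$ be the extension of function fields and put $K_1=\widehat K^{\mathfrak A_4}$. This field has degree five over $K$. It is purely transcendental over $\mathbb C$, by Lüroth's theorem applied to the first factor. Let $\sigma_1,\dots,\sigma_5$ be its $K$-embeddings in $\widehat K$.

Choose a general $\widehat\Delta\in|\mathcal O_{\widehat B}(d,d)|$. It is smooth, and no two of its $60$ translates share a component. Let $\Delta\subset B$ be its reduced image. The pull-back of $\Delta$ is the sum of the translates. Hence $\Delta\sim\mathcal O(d,60d)$, and
$$\operatorname{mult}_\xi\Delta\le60\ \text{ for all }\xi,\qquad \Delta-dA\ \text{ is nef}. \tag{5}$$

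For each component $w$ of $\Delta$, fix an extension $\widehat w$ to $\widehat K$. Fix also a divisor $\widehat w_0$ of $\widehat K$ that has trivial stabilizer and does not lie over a component of $\Delta$. All these valuations have trivial stabilizers, so their compositions with the $\sigma_i$ are pairwise inequivalent valuations of $K_1$.

By weak approximation, there is a linear form $\ell\in K_1[x_0,x_1,x_2]$ whose conjugates $\ell_i=\sigma_i(\ell)$ are integral at all these valuations and reduce as follows:

- modulo $\widehat w_0$, to five complex linear forms, any three of which are independent;
- modulo each $\widehat w$, to $x_0,\ x_1,\ x_0+x_1,\ x_2,\ x_1+x_2$, in this order.

Write $[ijk]=\det(\ell_i,\ell_j,\ell_k)$. By the first condition, these determinants are nonzero for distinct indices. By the second,
$$\chi=\frac{[123][145]}{[124][135]}\quad\text{satisfies}\quad\widehat w(\chi)\ge1\ \text{ for each component } w \text{ of }\Delta. \tag{6}$$

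Let $F=K(\mathbb P^2)$, a purely transcendental field of dimension $n$. Let $S$ be the divisor of $F$ defined by $Q=\ell_1\cdots\ell_5$, which is irreducible over $K$. Its function field is that of a line over $K_1$, so $S$ is rational. Identifying a standard affine chart of $\mathbb P^2\times B$ with $\mathbb A^n$ realizes $S$ as a hypersurface in $\mathbb P^n$.

The ten points $\{\ell_i=\ell_j=0\}$ form one closed point of $\mathbb P^2_K$. Let $T$ be its blow-up, $E$ the exceptional divisor and $H$ the class of a line. On $T$,
$$K_T=-3H+E,\qquad S=5H-2E,\qquad H^2=1,\qquad E^2=-10 .$$
Geometrically, $S\subset T$ consists of five disjoint smooth curves, permuted transitively by the Galois group.

**Lemma 8.** $\bar\kappa(\mathbb P^n,S)=-\infty$.

*Proof.* The class $4H-E=\frac15(4S+3E)$ has degree $0$ on $S$ and degree $10$ on $E$, so it is nef. We have $(K_T+S)\cdot(4H-E)=-2$. So no positive multiple of $K_T+S$ is effective.

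Take a smooth projective model of $F$ over $B$ on which $S$ is smooth and whose generic fibre dominates $T$. Such a model computes $\bar\kappa$. An effective multiple of its log canonical divisor would restrict to the generic fibre and push forward to an effective multiple of $K_T+S$. ∎

### 6.2. Two inequalities

Now fix **any** identification of $F$ with $\mathbb C(\mathbb P^n)$. Let $k$ be the degree of $S$ in this $\mathbb P^n$, with $k=0$ if $S$ does not appear as a hypersurface. Define $k'$ in the same way for $E$.

By flattening, choose a smooth projective model $W$ of $F$, with morphisms $\varphi:W\to\mathbb P^n$ and $\widetilde\pi:W\to\widetilde B$, such that:

- the generic fibre $W_K$ dominates $T$, and $S\subset W$ is smooth;
- every prime divisor whose image in $\widetilde B$ has codimension at least two is $\varphi$-exceptional.

Let $\pi:W\to B$ be the induced map. Let $\Lambda\subset W$ be the preimage of a general line of $\mathbb P^n$. It has nonnegative intersection with effective divisors and zero intersection with $\varphi$-exceptional divisors. Moreover
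$$K_W\cdot\Lambda=-(n+1),\qquad S\cdot\Lambda=k,\qquad E\cdot\Lambda=k',\qquad h:=\pi^*A\cdot\Lambda\ge1 .$$

**Lemma 9.** $3k+k'\ge(\frac d{12}-5n)\,h$.

*Proof.* Let $\eta$ be a form of $K$ of weight one, and take $K_B$ to be its divisor on $B$. With $\Omega$ the Euler form of $\mathbb P^2$, consider the relative forms
$$\theta_{ijl}=d\log\frac{\ell_i}{\ell_l}\wedge d\log\frac{\ell_j}{\ell_l}=\frac{[ijl]\,\Omega}{\ell_i\ell_j\ell_l}.$$
Put $\omega=\prod_{i<j<l}(\theta_{ijl}\wedge\eta)$, a form of weight $10$ of $\widehat F=F\widehat K$. It is $G$-invariant up to sign, hence invariant because $G$ is perfect. So it is a form of $F$. It equals $(\Omega\wedge\eta)^{10}/Q^6$ times an element of $K^*$.

*Horizontal divisors.* We have $\operatorname{ord}_S\omega=-\frac35$ and $\operatorname{ord}_E\omega=1-\frac65=-\frac15$. The divisor $\frac35S+\frac15E$ has multiplicity at most $\frac45$ on $T$. By Lemma 1 there is no other horizontal pole.

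*Vertical divisors.* Let $v|_K=ew$. Let $\widehat v$ be a divisor of $\widehat F$ over $v$, with ramification index $r$. Hurwitz's formula gives
$$\operatorname{ord}_{\widehat v}\omega+1=r(\operatorname{ord}_v\omega+1).$$
Write $\eta=f\,d\log y_1\wedge\dots\wedge d\log y_{n-2}$. Here $y_1$ is a uniformizer of $w$, and the other $y_i$ lift a transcendence basis of the residue field. Then $w(f)=\operatorname{ord}_w\eta+1$.

Thus $\omega$ is $f^{10}$ times a product of ten wedges of logarithmic differentials. Each such wedge has at most a simple pole along $\widehat v$. Hence $\operatorname{ord}_v\omega+1\ge e(\operatorname{ord}_w\eta+1)$, and so
$$\operatorname{ord}_v\omega\ge e\operatorname{ord}_w\eta .$$

If $w$ is a component of $\Delta$, choose $\widehat v$ over $\widehat w$. This is possible because $\operatorname{Gal}(\widehat F/F)=G$. The identity
$$\theta_{123}\,\theta_{145}=\chi\,\theta_{124}\,\theta_{135}$$
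shows that $\omega$ is also $\chi f^{10}$ times a product of ten such wedges. By (6), $\widehat v(\chi)\ge re$. So in this case
$$\operatorname{ord}_v\omega\ge e\,(\operatorname{ord}_w\eta+\tfrac1{10}).$$

Now $\operatorname{ord}_w\eta=w(K_B)+a_B(w)$. If $w$ is not a component of $\Delta$, then $a_B(w)\ge w(\Delta)/60$, by (5) and Lemma 1. So in both cases $\operatorname{ord}_v\omega\ge v(\pi^*(K_B+\frac1{60}\Delta))$.

We have shown that
$$\operatorname{div}_W(\omega)+\tfrac35S+\tfrac15E-\pi^*\big(K_B+\tfrac1{60}\Delta\big)$$
is effective. Intersecting with $\Lambda$ and using (5) gives $\frac35k+\frac15k'\ge(\frac d{60}-n)h$. ∎

**Lemma 10.** $k'\le25k+50nh$.

*Proof.* Let $M=\varphi^*|\mathcal O_{\mathbb P^n}(1)|$. It induces a nonconstant linear system $M_T$ on $T$, defined over $K$ and without fixed components. Write its class as $\alpha H-\nu E$, with $\alpha>0$ and $\nu\ge0$.

From $M_T\cdot S\ge0$ we get $\alpha\ge4\nu$. Hence $M_T^2=\alpha^2-10\nu^2\ge\frac38\alpha^2>0$. Put $\sigma=\sqrt{M_T^2}\ge1$. Choose a rational number $c$ with $0.9\le c\sigma\le1$, and set
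$$a=\frac{3-c\alpha}5,\qquad\beta=1-2a-c\nu=\frac{c(2\alpha-5\nu)-1}5 .$$
Then
$$K_T+aS+cM_T\sim_{\mathbb Q}\beta E. \tag{7}$$

Since $0.9\le c\alpha\le\sqrt{8/3}$, we have $0<a\le0.42$. The identity
$$(2\alpha-5\nu)^2-\tfrac32\sigma^2=\tfrac52(\alpha-4\nu)^2$$
gives $2\alpha-5\nu\ge\sqrt{3/2}\,\sigma$. Therefore
$$\beta\ge\frac{0.9\sqrt{3/2}-1}{5}>\frac1{50}.$$

Let $\xi$ be a geometric point of $T$ and put $\mu=\operatorname{mult}_\xi M_T$. Intersecting two general members gives $\mu^2\le\sigma^2$, so $c\mu\le1$. If $\xi\in S$, then $\xi$ has at least five Galois conjugates. In that case $5\mu^2\le\sigma^2$, and
$$a+c\mu\le0.42+1/\sqrt5<1 .$$
So $\operatorname{mult}_\xi(aS+cM_T)\le1$ for every $\xi$.

Apply Lemma 1 over $\overline K$, using at each centre a general member of $M_T$. The pair $(T,aS+cM_T)$ then has nonnegative discrepancy at every divisor exceptional over $T$. With (7), this yields
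$$(K_W+aS+cM)|_{W_K}\sim_{\mathbb Q}Z,$$
where $Z$ is effective, is exceptional over $\mathbb P^2_K$, and contains $E$ with coefficient $\beta$. Since $Z$ is exceptional, $rZ$ is the only member of $|rZ|$ for every sufficiently divisible $r$.

Take a general $D\in M$. The pair $(W,aS+cD)$ has simple normal crossings and coefficients in $[0,1]$. Put $L=K_{W/\widetilde B}+aS+cD$. For sufficiently divisible $r$, the sheaf $\widetilde\pi_*\mathcal O(rL)$ has rank one and is weakly positive.

Fix $A'$ ample on $\widetilde B$. For each $j\geq1$ there is therefore $l\geq1$ such that $jlrL+l\widetilde\pi^*A'$ has a nonzero section over the preimage of an open subset of $\widetilde B$ whose complement has codimension at least two.

The poles of this section on $W$ are $\varphi$-exceptional. Its divisor restricts to $jlrZ$ on $W_K$, so it contains $E$ with coefficient $jlr\beta$. Intersect with $\Lambda$, divide by $jlr$ and let $j\to\infty$. We obtain $L\cdot\Lambda\ge\beta k'$.

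Since $K_{\widetilde B/B}$ is effective, $\widetilde\pi^*K_{\widetilde B}\cdot\Lambda\ge\pi^*K_B\cdot\Lambda\ge-nh$. Hence
$$\frac{k'}{50}\le L\cdot\Lambda\le-(n+1)+ak+c+nh\le\frac k2+nh .\qquad∎$$

### 6.3. Proof of Theorem C

Lemmas 9 and 10 give $28k\ge(\frac d{12}-55n)h$. Since $h\ge1$ and $d>660n$,
$$k\ge\frac{d-660n}{336}>0 .$$
This holds for every identification of $F$ with $\mathbb C(\mathbb P^n)$. So no Cremona transformation contracts $S$, and every Cremona image of $S$ has degree at least $(d-660n)/336$.

The hypersurface $S$ is rational, and $\bar\kappa(\mathbb P^n,S)=-\infty$ by Lemma 8. Taking $d$ large proves the theorem. ∎
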